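\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\def\R{\mathbb{R}}
\def\ve{\varepsilon}
\def\p{\partial}
\def\reg{\operatorname{reg}}
\def\dist{\operatorname{dist}}
\def\qed{\hfill$\Box$\medskip}
\def\pf{\noindent\textbf{Proof}\quad}
\def\hd#1{\medskip\noindent\textbf{#1}\quad}

\begin{document}

\begin{center}
{\Large\bf Boundary Harnack Inequalities, Minimal Foliations\\[1mm] and Entire Graphs for Singular Minimizing Cones}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\tableofcontents}

\section{Introduction}

In [L1], Lohkamp treats the singular set of an area minimizing hypersurface as a boundary. He proves boundary Harnack inequalities along it for linear operators that satisfy a Hardy inequality. Here we prove such an inequality for the minimal surface equation itself, near cones whose singular set may have any number of strata. We apply it to two classical problems.

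\hd{The Two Problems} Hardt and Simon [HS] showed that each side of an area minimizing hypercone $C$ with an isolated singularity contains exactly one complete area minimizer, up to dilation. It is smooth and its dilates foliate that side. Wang [W] proved existence for all minimizing hypercones. For non-isolated singularities, uniqueness is known for cylinders $C_0\times\R^k$ over strictly minimizing and strictly stable cones $C_0$ with an isolated singularity. This is due to Edelen and Sz\'ekelyhidi [ES], after work of Simon [S2]. The general statement was announced in [L2], but Wang regards that argument as incomplete, and the question is listed as open in [NNS] and [N2].

The second problem is the converse to De Giorgi's theorem that a non-planar entire minimal graph blows down to a cylinder $C\times\R$ over a singular minimizing cone. Which cones occur? Bombieri, De Giorgi and Giusti [BDG] realized the Simons cones. Simon [S1] realized a class of cones with an isolated singularity, modelled on the isoparametric ones.

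We solve both problems for cones of finite type that satisfy the usual strictness conditions along their strata. We assume no symmetry, no integrability and no bound on the depth of the singular set.

\hd{Notations} $C\subset\R^{n+1}$ is a singular area minimizing hypercone with tip $0$. Its singular set is $\Sigma$, and $\rho=\dist(\cdot,\Sigma)$. We write $C=C_0\times\R^k$ and $x=(x',x'')$, with $k$ maximal, and call $C_0$ the \emph{cross section}. On a minimal hypersurface we set
\[J=\Delta+|A|^2,\qquad Q(\zeta)=\int|\nabla\zeta|^2-|A|^2\zeta^2 .\]
Integrals are taken over the regular part, and test functions have compact support there. An $m$-dimensional cone is \emph{strictly stable} if $Q(\zeta)\ge c\int\zeta^2/|x|^2$ for some $c>0$. It is \emph{strictly minimizing} [HS] if, for some $c>0$, every competitor for its part in $B_1$ that avoids $B_t$, $0<t<1$, has mass larger by at least $ct^m$.

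A \emph{model} of $C$ is a limit of a sequence $r_j^{-1}(C-x_j)$ with $x_j\in C$ and $r_j>0$. If $|x_j'|/r_j$ stays bounded, the model is a translate of $C$. If $|x_j'|/r_j\to\infty$, it is invariant under at least $k+1$ independent translations, and we call it \emph{proper}. Models of models are models.

\hd{Definition 1} \emph{$C$ has \textbf{finite type} if its models are congruent to finitely many cones. Such a cone is \textbf{strict} if the cross sections of all its singular models are strictly minimizing and strictly stable. It is \textbf{strict off the tip} if $k=0$ and this holds for all proper singular models.}

\hd{Examples} 1. A minimizing cone with an isolated singularity is strict off the tip. If it is strictly minimizing and strictly stable, then it is strict, and so are its products with $\R^k$.

2. Cui [C] proved that the cones $D_m=\{\operatorname{Re}\det Z=0\}\subset\mathbb C^{m\times m}$, $m\ge2$, are strictly minimizing and strictly stable. They have $m-1$ singular strata, and they are strict. To see this, bring a singular point of rank $l\ge1$ to the form $\operatorname{diag}(Z^0,0)$ by unitary matrices. Near it, replace the block $Z_{22}$ by
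\[(\det Z_{11}/\det Z^0)^{1/(m-l)}\,(Z_{22}-Z_{21}Z_{11}^{-1}Z_{12}).\]
This local diffeomorphism has the identity as its differential at the given point. It carries the cone to a rotated copy of $D_{m-l}\times\R^{2m^2-2(m-l)^2}$. By induction, the singular models are cylinders over $D_2,\dots,D_m$. The same argument applies to the complex Pfaffian cones of [C].

\hd{Statement of Results} By [W], Th.~1.1 and its proof, each side of $C_0$ contains a smooth area minimizing boundary at distance $1$ from the tip. It is transversal to the rays, and its dilates foliate that side. We fix one on each side and multiply by $\R^k$. This gives a continuous function $\lambda$ on $\R^{n+1}$, positively homogeneous of degree one, with $|\lambda|\le|x'|$. Its level sets $S_t=\{\lambda=t\}$ are area minimizing boundaries, smooth for $t\neq0$. We call all of them \emph{leaves}, including $S_0=C$.

\hd{Theorem 1 (Uniqueness of the Foliation)} \emph{Let $C$ be strict, or strict off the tip. Then every area minimizing boundary in the closure of one side of $C$ is a leaf. The same holds for every nonzero stationary integral $n$-varifold supported there whose density at infinity is less than twice the density of $C$.}

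\medskip
Thus one-sided minimizers other than $C$ are smooth and unique up to dilation, and they inherit all symmetries of their side. The uniqueness theorems of [HS] and [ES] correspond to Example 1.

A strict cone carries a distinguished positive Jacobi field $\varphi$, homogeneous of a degree $-\gamma<0$, cf.~\ref{ground}.

\hd{Theorem 2 (Entire Minimal Graphs)} \emph{For every strict cone $C\subset\R^{n+1}$ there is an entire solution $u:\R^{n+1}\to\R$ of the minimal surface equation whose graph has $C\times\R$ as its only tangent cone at infinity. It satisfies}
\[\max_{B_r}|u|=r^{1+\gamma+o(1)}\quad\mbox{\emph{as} } r\to\infty .\]

In particular, every strictly minimizing and strictly stable cone with an isolated singularity occurs in the Bernstein problem.

Both results come from estimates up to $\Sigma$. Let $F(t)$ be the volume of the part of $B_1$ between $C$ and $S_t$, taken with the sign of $t$, and set $f=F(\lambda)$. Near $\reg C$, the function $f$ is approximately the height over $C$ divided by $\varphi$. So it plays the role of the quotient of two solutions in [L1], Th.~4.

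\hd{Theorem 3 (Nonlinear Boundary Harnack Inequality)} \emph{Let $C$ be strict, or strict off the tip, and let $0<\theta<1$. There are $a,c>0$ with the following property. Let $Z$ be the support of a stationary integral $n$-varifold in $B_4$ of mass at most $(2-\theta)\,\mathcal H^n(C\cap B_4)$. Suppose $\tau\le f\le\tau+\Lambda$ on $Z$, where $\Lambda>0$ and $|\tau|+\Lambda\le a$. Then}
\[\sup_{Z\cap\overline B_1}(f-\tau)\ge\theta\Lambda\quad\Longrightarrow\quad\inf_{Z\cap\overline B_1}(f-\tau)\ge c\Lambda .\]

\hd{Remark} We do not settle either problem for arbitrary minimizing cones. The proofs use strictness to obtain a Hardy inequality on the leaves. They use finite type to identify the blow-ups of the leaves.

\hd{Methods} In [L1], Th.~10, the Jacobi operator has a nonnegative weighted principal eigenvalue, while the potential theory needs a positive one. In Ch.~2 we prove positivity on all leaves of a strict cone. For related quantitative forms of minimality see [N1] and [N2]; the latter also combines the calibration by Wang's foliation with the Harnack inequality of [BG].

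Near $\Sigma$, a minimal hypersurface close to a leaf need not be a graph over it, so the linear theory does not apply there. In Ch.~3 we handle this by a Liouville theorem, proved by induction over the strata. It yields a non-concentration estimate of the kind used for cylindrical cones in [Sz] and [ES]. We borrow the chain argument from the classical Carleson estimate, and the iteration over thinner and thinner regions from De Silva and Savin [DS].

In Ch.~4 we solve Dirichlet problems on large balls. Jacobi fields of degree at most $1-\gamma$ could make the limit asymptotic to a different cone, or keep it from being entire. We remove them by a degree argument. Prescribing finitely many modes in this way goes back to [CHS].

\section{Potential Theory on the Leaves}

In Ch.~2 and 3, $C$ is strict or strict off the tip. We argue by induction on $\dim C_0$. The proper singular models of $C$ are strict and have cross sections of smaller dimension. \emph{We may therefore assume Theorem 1 and Propositions \ref{hardy} and \ref{liou} for them.} At the start of the induction there are no such models.

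\subsection{Leaves and their Blow-ups}

We freely use compactness, density bounds and Allard's regularity theorem for area minimizing boundaries and stationary integral varifolds. We also use two facts about a complete area minimizing boundary $H\subset\R^{n+1}$.

\begin{description}
\item[(BG)] $\reg H$ is connected. There is $b=b(n)\ge1$ so that every positive superharmonic function $w$ on $\reg H\cap B_{br}(x)$ satisfies
\[\int_{H\cap B_r(x)}w\le b\,r^n\inf_{\reg H\cap B_r(x)}w .\]
See [BG], in particular Th.~6, and [W], Cor.~3.5.
\item[(MP)] Let $Z$ be the support of a stationary integral $n$-varifold in an open set $U$. If $Z$ lies in one closed side of $H$ and meets $H$, then $Z$ contains a component of $\reg H\cap U$. At regular points of $H$ this is [SW]. By [I], two such supports cannot meet in a nonempty $\mathcal H^{n-2}$-null set, so contact only at singular points is impossible.
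\end{description}

For a leaf $T$ we set
\[d=\dist(\cdot,T),\qquad\delta=\max\{\rho,d\}.\]
We write $\tilde\rho\asymp\rho$ for a regularized distance, with $|\nabla\tilde\rho|+\rho|\nabla^2\tilde\rho|\lesssim1$.

\begin{lemma}[Blow-ups]\label{blow}
Let $T_j$ be leaves, and let $x_j,r_j$ satisfy $\delta_j(x_j)\lesssim r_j$. Rescale by $x\mapsto(x-x_j)/r_j$. Along a subsequence, $C$ converges to a singular model $C'$, the function $\rho$ converges to that of $C'$, and $T_j$ converges to a leaf $T'$ of $C'$. The convergence of $T_j$ is smooth, with multiplicity one, where $\rho>0$.
\end{lemma}

\pf Limits of singular points are singular. Suppose a singular point of $C'$ were not such a limit. Rescaling at points of almost maximal curvature would then give a smooth non-flat model. This is impossible, because models are translates of cones. So $\rho$ converges.

The limit $T'$ is an area minimizing boundary in one closed side of $C'$. If $C'$ is proper, $T'$ is a leaf by Theorem 1 for $C'$. Otherwise this follows from the homogeneity of $\lambda$. Leaves are smooth where $\rho>0$, so Allard's theorem gives the last claim.\qed

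Consequently there is $c_0>0$ so that every leaf is a single graph in $B_{c_0\rho(x)}(x)$ around each of its points $x\notin\Sigma$, with scale invariant estimates. In particular $|A|\lesssim1/\rho$, and local elliptic estimates hold uniformly on these balls. Thus $1/\rho$ can serve in place of the skin transform of [L1].

\begin{lemma}[The Volume Parameter]\label{vol}
There is $a_0>0$ so that for $T=\{f=\tau\}$ and $x\in B_4$ with $|\tau|,|f(x)|\le a_0$,
\begin{equation}\label{fd}
d(x)\,\delta(x)^n\lesssim|f(x)-\tau|\lesssim d(x).
\end{equation}
The second inequality holds for all $x\in B_4$. Moreover $tF'(t)\asymp F(t)$ for $0<|t|\le1/2$.
\end{lemma}

\pf On $S_t$, $0<|t|<1$, the speed $1/|\nabla f|$ is a positive Jacobi field, hence superharmonic. By the coarea formula its integral over $B_1$ is $1$. So (BG) bounds it from below on $B_{10}$, and $f$ is Lipschitz there.

For $|t|\le1/2$, (BG) also bounds the integral of the speed over $B_{10}$. Hence the region between $T$ and the leaf through $x$ has volume $\lesssim|f(x)-\tau|$ in $B_{10}$. If $d(x)\ll\rho(x)$, the two leaves are ordered graphs near $x$, and the Harnack inequality for their difference shows that this volume is $\gtrsim d\rho^n$. If $d(x)\gtrsim\rho(x)$, apply the volume density bound for the leaf through $x$ in $B_{d(x)}(x)$. It shows that the volume is $\gtrsim d^{n+1}$. This proves (\ref{fd}).

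Now let $t>0$; the other sign is symmetric. Since $F(t)/t^{n+1}$ is the volume of $\{0<\lambda<1\}\cap B_{1/t}$, we have $tF'\le(n+1)F$. Also
\[F'(t)=t^n\int_{S_1\cap B_{1/t}}|\nabla\lambda|^{-1}.\]
So (BG) gives $F'(s)\lesssim F'(t)$ for $s\le t\le1/2$, and thus $F\lesssim tF'$.\qed

\subsection{Hardy Inequalities for the Jacobi Operator}

We consider the inequality
\begin{equation}\label{H}
Q(\zeta)\ge2\kappa\int_T\zeta^2/\rho^2 .
\end{equation}

\begin{proposition}[Hardy Inequalities]\label{hardy}
There are $\kappa,\sigma_0>0$ so that (\ref{H}) holds on every leaf $T$ for all $\zeta$ supported in $\{\rho<\sigma_0|x'|\}$. If $C$ is strict, then (\ref{H}) holds on every leaf for all $\zeta$.
\end{proposition}

\pf \textbf{Localization.} Fix a large $\ell$. Take a quadratic partition of unity in the variable $\log\rho/\ell$, with supports $\{e^{\ell(j-1)}\le\rho\le e^{\ell(j+1)}\}$. Multiply its $j$-th member by a quadratic partition of unity of $\R^{n+1}$ of mesh $\ell e^{\ell(j+1)}$. We obtain functions $\chi_i$ with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\lesssim(\ell\rho)^{-2}$. They satisfy
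\[Q(\zeta)=\sum_iQ(\chi_i\zeta)-\int\zeta^2\sum_i|\nabla\chi_i|^2 .\]
On the support of $\chi_i$, the function $\rho$ is comparable to a constant $r_i$, and the diameter of the support is $\lesssim r_i$. These bounds depend on $\ell$.

Suppose $\rho/|x'|$ is small enough somewhere on this support. By \ref{blow}, the leaf is then smoothly close there to a leaf of a proper model. So $\chi_i\zeta$ satisfies (\ref{H}), with a constant independent of $\ell$. Choosing first $\ell$ and then $\sigma_0$ proves the first claim.

\textbf{The cone.} Let $C$ be strict. By Fubini's theorem we may take $k=0$. For the remaining $\chi_i$ we use $Q\ge0$. On $C$ this gives
\[\int\zeta^2/\rho^2\lesssim Q(\zeta)+\int\zeta^2/|x|^2,\]
and strict stability yields (\ref{H}).

\textbf{The smooth leaves.} It suffices to treat $S_1$. Far from the tip, each piece of $S_1$ is close to $C$ or to a leaf of a proper model. So the localization gives, for some $R$,
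\begin{equation}\label{ess}
\int_{S_1}\zeta^2/\rho^2\lesssim Q(\zeta)+\int_{S_1\cap B_R}\zeta^2 .
\end{equation}
The function $\psi=\lambda/|\nabla\lambda|$ is a positive Jacobi field on $S_1$, so $Q(\zeta)=\int\psi^2|\nabla(\zeta/\psi)|^2$. If (\ref{H}) fails for all $\kappa$, there are $\zeta_j$ with $\int\zeta_j^2/\rho^2=1$ and $Q(\zeta_j)\to0$. They subconverge locally in $L^2$ to a multiple of $\psi$, which is nonzero by (\ref{ess}). Hence $\int\psi^2/\rho^2<\infty$, and
\[I(R):=\int_{S_1\cap B_R}\psi^2=o(R^2).\]

We show that this contradicts strict minimality. On $\{\lambda>0\}\cap B_1$ set $v=\lambda/(1-|x|)$, and let $Y=\nabla\lambda/|\nabla\lambda|$, which is divergence free. For almost every $s\in(0,1)$, the set $\{v=s\}$ is a competitor for $C\cap B_1$ that avoids $B_{s/2}$. Its excess mass is $E(s)=\int_{\{v=s\}}(1-Y\cdot\nu)$.

We have $\nabla\log v=Y/\psi+e$ with $|e|=(1-|x|)^{-1}=v/\lambda$. Concavity of the square root gives $|\nabla\log v|-Y\cdot\nabla\log v\le\psi|e|^2/2$. Two applications of the coarea formula now give
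\[\int_t^{2t}E(s)\frac{ds}s\le2t^2\int_{\{0<\lambda<2t\}\cap B_1}\frac\psi{\lambda^2}\,dx=2t^2\int_0^{2t}s^{n-1}I(1/s)\,ds=o(t^n).\]
But strict minimality says $E(s)\gtrsim s^n$.\qed

\subsection{Positive Solutions}

Assume (\ref{H}) holds on a leaf $T$ within some open set. Let $P=J+\mu\rho^{-2}$ with $\mu\in\{0,\kappa\}$. A function $v$ on $\reg T$ has \emph{finite energy} if $v/\rho$ is square integrable on compact subsets of that open set. For solutions on smooth leaves this is automatic.

Let $v\ge0$ have finite energy and satisfy $Pv\ge0$ weakly. Testing with $\zeta^2v$ gives
\begin{equation}\label{cac}
\kappa\int\zeta^2v^2/\rho^2\le\int|\nabla\zeta|^2v^2 .
\end{equation}
The support of $\zeta$ may meet $\Sigma$, since cutting off at $\rho\asymp s$ costs $s^{-2}\int_{\rho\le2s}v^2\to0$. As $|A|\lesssim1/\rho$, the right side also bounds $\int\zeta^2|\nabla v|^2$ up to a constant.

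Let $w>0$ solve $Pw=0$. Let $B_r$ be a ball centered on $\Sigma$ that meets $T$, and assume a large fixed multiple of it lies in the open set. Since $w$ is superharmonic, (BG) and the local Harnack inequality give
\begin{equation}\label{pol}
w\lesssim(r/\rho)^n\inf_{T\cap B_r}w\quad\mbox{on } T\cap B_r .
\end{equation}
If $w$ has finite energy, then for a fixed $\eta>0$ also
\begin{equation}\label{agm}
\int_{T\cap B_r}w^2\rho^{-2-\eta}\lesssim r^{n-2-\eta}\Big(\inf_{T\cap B_r}w\Big)^2 .
\end{equation}
To see this, normalize $r$ and the infimum to $1$, and insert $\zeta^{n+1}$ into (\ref{cac}) for a cut-off function $\zeta$. For small $\theta$, the part of the right side over $\{\rho\le\theta\zeta\}$ is absorbed on the left. The rest is bounded by (\ref{pol}). This is the case $\eta=0$. For small $\eta>0$, insert $\zeta\max\{\rho,s\}^{-\eta/2}$, absorb again and let $s\to0$.

Hence, in the situation of \ref{blow}, suitably normalized positive solutions of finite energy subconverge to a positive solution of finite energy.

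We also need a barrier. Let $w>0$ solve $Jw=-\kappa w/\rho^2$ on all of $\reg T$. Then $|\nabla\log w|\lesssim1/\rho$. So, for small $\theta>0$,
\begin{equation}\label{bar}
g=w\cdot\big((1+|x|^2)/\tilde\rho\big)^\theta\quad\mbox{satisfies}\quad Jg<0 ,
\end{equation}
and the sublevel sets of $g/w$ are compact subsets of $\reg T$.

The next lemma is a form of the linear boundary Harnack inequality of [L1]. We need it for subsolutions, so we prove it directly.

\begin{lemma}[Linear Boundary Harnack Inequality]\label{lin}
Let $C$ be strict, and let $T$ be a leaf that meets $B_1$. Let $w>0$ solve $Pw=0$ on $\reg T$, and let $v$ be a subsolution of finite energy in $B_2$. Then
\[\sup_{T\cap B_1}v/w\lesssim\|v_+\|_{L^2(T\cap B_2)}\big/\inf_{T\cap B_2}w .\]
\end{lemma}

\pf Normalize the norm and the infimum to $1$. For a small $\sigma$ and a large $N\ge1$, set
\[\sigma_j=4^{-j}\sigma,\qquad s_j=1+2^{-j-1},\qquad v_j=(v-(2-2^{-j})Nw)_+ .\]
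We show that $v_j=0$ on $B_{s_j}\cap\{\rho>\sigma_j\}$. For $j=0$ this follows from local boundedness of subsolutions, once $N=N(\sigma)$ is large.

Suppose it holds for $j$. By (\ref{cac}), the integral of $v_j^2$ over a ball of radius at most $s_j$ drops by half when we reduce the radius by a fixed multiple of $\sigma_j$. Hence on $B_{s_{j+1}}\cap\{\rho>\sigma_{j+1}\}$ we have
\[v_j\lesssim\sigma_{j+1}^{-n/2}\,2^{-c2^j/\sigma}.\]
For small $\sigma$ this gives $v_j<2^{-j-1}$ for all $j$, so $v_{j+1}=0$ there. In the limit, $v\le2Nw$ on $B_1$.\qed

\begin{corollary}[Ground States]\label{ground}
Let $C$ be strict, and let (\ref{H}) hold on all leaves.
\begin{enumerate}
\item[(i)] Up to multiples, each leaf carries exactly one positive solution of $Pw=0$ of finite energy. It does not depend on $x''$.
\item[(ii)] On $C$, the solutions $\varphi$ for $\mu=0$ and $w$ for $\mu=\kappa$ are homogeneous of degrees $-\gamma$ and $-\gamma'$, with $0<\gamma<\gamma'$. On every leaf, the solution for $\mu=\kappa$ satisfies $\inf_{B_R}w\le R^{-\gamma'+o(1)}$.
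\item[(iii)] Normalize $\int_{C\cap B_1}\varphi=1$. As $\tau\to0$, the leaf $\{f=\tau\}$ has height $\tau\varphi\,(1+o(1))$ over compact subsets of $\reg C$. For $s>0$ we have $F(st)/F(t)\to s^{1+\gamma}$ as $t\to0$.
\end{enumerate}
\end{corollary}

\pf (i) On smooth leaves, positive solutions exist by (\ref{H}) and exhaustion. On $C$ we obtain one as a limit. Let $v,w$ be two of them. Apply \ref{lin} and (\ref{agm}) to $v/w$ and to $w/v$ on large balls. This gives $\sup v/w\lesssim\inf v/w$ on the whole leaf. The same estimate for $v-(\inf v/w)\,w$ shows that this function vanishes. So translation in $x''$ multiplies $w$ by an exponential factor, and (\ref{pol}) forces that factor to be $1$.

(ii) Uniqueness gives homogeneity. Positive Jacobi fields tend to infinity at singular points [W], so $\gamma>0$. Now $\varphi$ is a subsolution for $\mu=\kappa$, so $\varphi\lesssim w$ on $B_1$ by \ref{lin}. If $\gamma'\le\gamma$, then $\varphi/w$ is bounded on all of $\reg C$. In that case $\varphi/g$ attains a positive maximum, contrary to (\ref{bar}). The last claim follows by iteration over dyadic scales, since the normalized blow-downs of $w$ converge to the homogeneous solution.

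(iii) By (i) and (\ref{agm}), the speeds $1/|\nabla f|$ converge to $\varphi$ as $\tau\to0$, and so do their integrals over balls. Integration in $\tau$ gives the height. It also shows that the volume between $C$ and $S_t$ in $B_{1/s}$ is $s^{\gamma-n}|F(t)|(1+o(1))$. By scaling, this volume equals $s^{-n-1}|F(st)|$.\qed

From (iii) we obtain, for $0<s\le1$ and $|t|\le1$,
\begin{equation}\label{pot}
|F(st)|\lesssim s^{\max\{1,\gamma\}}|F(t)|,\qquad\mbox{and}\qquad|F(t)|=|t|^{1+\gamma+o(1)}\ \mbox{ as } t\to0 .
\end{equation}

\section{The Nonlinear Theory}

A \emph{minimal set} in an open set $U$ is the support of a stationary integral $n$-varifold in $U$ whose mass ratios in balls contained in $U$ are bounded. Constants may depend on this bound. We state our results for the side of a leaf on which $f$ is larger. They hold equally for the other side.

\subsection{Non-Concentration near $\Sigma$}

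For a positive function $w$ on a leaf $T$ we set
\[\overline w(x)=\inf\{w(z)\,|\,z\in\reg T\cap B_{2\delta(x)}(x)\}.\]
The following statement carries the induction.

\begin{proposition}[Liouville Theorem]\label{liou}
Let $C$ be strict, and let $\kappa>0$ be any constant for which (\ref{H}) holds on all leaves. Let $w>0$ be a finite energy solution of $Jw=-\kappa w/\rho^2$ on $T=S_t$. Then every minimal set $Z$ in $\{\lambda>t\}$ on which $d/\overline w$ is bounded is empty.
\end{proposition}

We prove it in Ch.~3.2. The present section applies in two cases.
\begin{itemize}
\item In the \emph{outer case}, $\mathcal A=\overline B_1\cap\{|x'|=1\}$. Here we use only the induction hypothesis.
\item In the \emph{full case}, $\mathcal A=\overline B_1$. Here $C$ is strict, and we assume that \ref{liou} is already known for $C$ itself.
\end{itemize}

Let $p\in\Sigma$ with $\dist(p,\mathcal A)\le1/4$. By \ref{hardy}, there are $r_0\in(0,1/4)$ and $\kappa>0$, independent of $p$, so that (\ref{H}) holds in $B_{r_0}(p)$ on all leaves. We take $\kappa$ so small that (\ref{H}) also holds on all leaves of the proper singular models, and in the full case on all leaves of $C$.

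Fix $r_1\ll r_0$. Let $T=\{f=\tau\}$ with $\tau\ne0$ so small that $T$ meets $B_{r_1}(p)$. Choose a positive solution of $Jw=-\kappa w/\rho^2$ on $T\cap B_{r_0}(p)$ whose infimum over $B_{2r_1}(p)$ is $1$. By (BG),
\begin{equation}\label{wb}
1\le\overline w\lesssim\delta^{-n}\quad\mbox{on } B_{r_1}(p)\cap\{0<\delta\le r_1/2\}.
\end{equation}
We set $q=d/\overline w$.

\begin{lemma}[Doubling]\label{dbl}
There are $L,\sigma_1>0$, independent of $p$, $\tau$ and $w$, with the following property. Let $Z$ be a minimal set in $B_2\cap\{f>\tau\}$, and let $x\in Z\cap B_{r_1}(p)$ with $\delta(x)\le\sigma_1$. Then there is $x^*\in Z$ with $|x^*-x|\le L\delta(x)$ and $q(x^*)\ge2q(x)$.
\end{lemma}

\pf Suppose this fails at points $x_j$ for $L=j$ and $\sigma_1=j^{-2}$. Translate and rescale so that $x_j=0$ and $\delta_j(0)=1$. Renormalize so that $\overline w_j(0)=1$, and put $a_j=d_j(0)\le1$. Then
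\begin{equation}\label{dw}
d_j\le2a_j\overline w_j\quad\mbox{on } Z_j\cap B_j .
\end{equation}
By \ref{blow}, the leaves $T_j$ subconverge to a leaf $T'$ of a singular model. In the outer case this model is proper. So \ref{liou} is available for it in both cases. The $w_j$ subconverge to a positive solution $w'$ of finite energy on $T'$.

Suppose first that $a_j$ has a positive limit. Then the $Z_j$ subconverge to a minimal set in one side of $T'$, which contains $0$. We have $\limsup\overline w_j(z_j)\le\overline{w'}(z)$ when $z_j\to z\notin T'$. So $d\le2\overline{w'}$ on the limit set, contrary to \ref{liou}.

Now suppose $a_j\to0$. Then $0\in\reg T'$. Take the barrier $g$ of (\ref{bar}) on $T'$. Choose a compact neighborhood $D\subset\reg T'$ of $0$ with $g>4g(0)\,w'$ on $\p D$. Transplant $g$ and $D$ to $T_j$, and extend $g$ constantly along normals to a thin tube of fixed width over $D$.

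In this tube, (\ref{dw}) gives $d_j/g\lesssim a_j$ on $Z_j$. Over $\p D$ it gives $d_j/g\le(1/2+o(1))\,a_j/g(0)$. At $0$ the quotient equals $(1+o(1))\,a_j/g(0)$. So $d_j/g$ attains its maximum $a_j'\asymp a_j$ on $Z_j$ at an interior point of the tube. There $Z_j$ touches the graph of $a_j'g$ from below. The mean curvature vector of this graph is $a_j'(Jg+o(1))\nu$, which points towards the side containing $Z_j$. This contradicts the maximum principle for stationary varifolds.\qed

\begin{proposition}[Non-Concentration]\label{nc}
For every $\ve\in(0,1)$ there are $\sigma,a>0$ with the following property. Let $\Lambda>0$ and $|\tau|+\Lambda\le a$. Let $Z$ be a minimal set in $B_2\cap\{f>\tau\}$ with
\begin{equation}\label{apr}
d\,\delta^n\le\Lambda\quad\mbox{on } Z,
\end{equation}
where $d$ and $\delta$ refer to $\{f=\tau\}$.
\begin{enumerate}
\item[(i)] If $\rho\le\sigma$ on $Z$, then $f\le\tau+\ve\Lambda$ on $Z\cap\mathcal A$.
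\item[(ii)] In any case $f-\tau\lesssim\Lambda$ on $Z\cap\mathcal A$.
\end{enumerate}
\end{proposition}

By (\ref{fd}), the bound (\ref{apr}) holds up to a constant whenever $f\le\tau+\Lambda$ on $Z$.

\medskip
\pf (i) We take $a\le\sigma^{n+1}$, so that $\delta\le\sigma$ on $Z$. Fix a point of $Z\cap\mathcal A$, and let $p$ be a nearest point of $\Sigma$. Choose nonzero levels $\tau_j\in(\tau,\tau+\ve\Lambda/2)$ with $\tau_{j+1}-\tau_j\ge2^{-j-4}\ve\Lambda$. Set
\[\sigma_j=4^{-j}\sigma,\qquad s_j=(1+2^{-j})\,r_1/2,\qquad Z_j=Z\cap\{f>\tau_j\}\cap B_{s_j}(p).\]
Let $d_j,\delta_j,q_j$ refer to the leaf $\{f=\tau_j\}$. Raising the level decreases $d$ and $\delta$ at points above it. So (\ref{apr}) persists on $Z_j$. We claim that
\begin{equation}\label{thin}
\delta_j\le\sigma_j\quad\mbox{on } Z_j .
\end{equation}

This holds for $j=0$. Assume it for $j$, and let $x_0\in Z_{j+1}$. As long as $x_i\in Z_j$, we use \ref{dbl} at the level $\tau_j$ to define $x_{i+1}=x_i^*$. By (\ref{wb}), $q_j\le d_j\le\sigma_j$ on $Z_j$. Since $q_j$ doubles at each step, the chain must leave $B_{s_j}(p)$. Until it does, (\ref{apr}) gives
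\[\delta_j(x_i)\le\min\Big\{\sigma_j,\ \big(\Lambda/(2^iq_j(x_0))\big)^{1/n}\Big\}.\]
Let $i_0$ be the least $i\ge0$ with $2^iq_j(x_0)\ge\Lambda\sigma_j^{-n}$. The length of the chain is $\lesssim\sigma_j(i_0+1)$, and it is at least $s_j-s_{j+1}$. For small $\sigma$ this forces $i_0\ge1+c2^j/\sigma$. With (\ref{wb}) we obtain
\[d_j(x_0)\,\delta_j(x_0)^n\lesssim q_j(x_0)\le\Lambda\,\sigma_j^{-n}\,2^{-c2^j/\sigma}.\]
On the other hand $f(x_0)>\tau_{j+1}$, so (\ref{fd}) gives $d_j(x_0)\gtrsim2^{-j}\ve\Lambda$. Therefore
\[\delta_{j+1}(x_0)^n\lesssim\ve^{-1}\,2^j\,\sigma_j^{-n}\,2^{-c2^j/\sigma}.\]
For $\sigma=\sigma(\ve)$ small, this implies $\delta_{j+1}(x_0)\le\sigma_{j+1}$ for all $j$. So (\ref{thin}) holds.

If the fixed point had $f>\tau+\ve\Lambda$, it would lie in every $Z_j$ with $d_j\gtrsim\ve\Lambda$. This contradicts (\ref{thin}).

(ii) On $Z\cap\{f>\tau+N\Lambda\}$ we have $d\gtrsim N\Lambda$, and so $\rho^n\lesssim1/N$. For a large fixed $N$ and a smaller $a$, part (i) applies to this set.\qed

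\subsection{Liouville Theorem and Uniqueness}

\noindent\textbf{Proof of \ref{liou}}\quad We first show that
\begin{equation}\label{dec}
\limsup_{x\in Z,\ |x'|\to\infty}\lambda(x)\le t .
\end{equation}
Let $x\in Z$ with $|x'|=R$ large. By \ref{ground}(i) we may translate so that $x''=0$. By (BG) we have $d\lesssim(R/\delta)^n\inf_{B_R}w$ on $Z\cap B_{2R}$. By \ref{ground}(ii), the set $R^{-1}Z$ therefore satisfies (\ref{apr}) with $\tau=F(t/R)$ and $\Lambda\le R^{-1-\gamma'+o(1)}$. The outer case of \ref{nc}(ii) gives
\[F(\lambda(x)/R)-F(t/R)\le R^{-1-\gamma'+o(1)}.\]
For each $t'>t$, \ref{ground}(iii) gives $F(t'/R)-F(t/R)=R^{-1-\gamma+o(1)}$. Since $\gamma<\gamma'$, we obtain (\ref{dec}).

Suppose $Z\ne\emptyset$. As $\lambda\le|x'|$, the number $t'=\sup_Z\lambda>t$ is finite, and it is approached at points with bounded $x'$. A limit of translates of $Z$ in $x''$ then lies in $\{\lambda\le t'\}$ and meets $S_{t'}$. By (MP) it contains $S_{t'}$. But it also satisfies (\ref{dec}), a contradiction.\qed

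From now on, the full case of \ref{nc} is available when $C$ is strict.

\medskip
\noindent\textbf{Proof of Theorem 3}\quad If $C$ is strict we use the full case. Otherwise $k=0$, and we use the outer case, where $\mathcal A=\p B_1$. This suffices, because by (MP) the extrema of $f$ on $Z\cap\overline B_1$ are attained on $\p B_1$.

Suppose the claim fails. Then there are $Z_j,\tau_j,\Lambda_j$ as in the statement, with $|\tau_j|+\Lambda_j\to0$ and
\[\sup_{Z_j\cap\mathcal A}(f-\tau_j)\ge\theta\Lambda_j,\qquad\inf_{Z_j\cap\mathcal A}(f-\tau_j)=o(\Lambda_j).\]
By the constancy theorem and the mass bound, the varifolds converge to $C$ with multiplicity one. So the convergence is smooth away from $\Sigma$. By (\ref{fd}), the heights of $Z_j$ above $\{f=\tau_j\}$, divided by $\Lambda_j$, subconverge to a Jacobi field $v\ge0$ on the connected set $\reg C\cap B_4$.

Suppose $v=0$. Then $\rho\to0$ uniformly on $Z_j\cap B_2\cap\{f>\tau_j+\theta\Lambda_j/2\}$. So \ref{nc}(i) gives $f-\tau_j\le3\theta\Lambda_j/4$ on $Z_j\cap\mathcal A$, a contradiction.

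Hence $v>0$. Given $\sigma>0$, (\ref{fd}) provides $c>0$ so that $f>\tau_j+2c\Lambda_j$ on $Z_j\cap B_2\cap\{\rho\ge\sigma\}$ for large $j$. Apply \ref{nc}(i) to the part of $Z_j$ \emph{below} the level $\tau_j+2c\Lambda_j$. On this part, $f$ differs from that level by at most $2c\Lambda_j$. So we can fix $\ve$ and $\sigma$ independently of $c$ and conclude $f\ge\tau_j+c\Lambda_j$ on $Z_j\cap\mathcal A$. This is again a contradiction.\qed

\noindent\textbf{Proof of Theorem 1}\quad Let $Z\subset\{\lambda\ge0\}$ be the support. Every tangent cone at infinity meets $C$ at $0$, so it contains $C$ by (MP). For an area minimizing boundary it then equals $C$, because its regular part is connected. In the varifold case, subtract $C$ once. A nonzero remainder would again contain $C$, which the density bound excludes. So in both cases the tangent cone is $C$, the mass bound of Theorem 3 holds at all scales, and
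\[\lambda_+(R):=\sup_{Z\cap\overline B_R}\lambda=o(R).\]
Let $\lambda_-(R)$ be the corresponding infimum. It decreases to $\lambda_0=\inf_Z\lambda\ge0$.

Suppose $\lambda$ is not constant on $Z$. Then $\lambda_+(R)-\lambda_0\gtrsim\lambda_+(R)\gtrsim1$ for large $R$. Since $\lambda_+$ grows sublinearly, there are arbitrarily large $R$ with
\[\lambda_+(4R)-\lambda_0\le8\,(\lambda_+(R)-\lambda_0).\]
By \ref{vol} we have $F(t')-F(t)\asymp F(t')\,(t'-t)/t'$ for $0\le t<t'\le1/2$. So Theorem 3 applies to $R^{-1}Z$ with $\tau=F(\lambda_0/R)$, $\Lambda=F(\lambda_+(4R)/R)-\tau$ and a fixed $\theta$. It gives
\[F(\lambda_-(R)/R)-F(\lambda_0/R)\gtrsim\Lambda\gtrsim F(\lambda_+(R)/R).\]
But $\lambda_-(R)\to\lambda_0$ and $tF'\asymp F$. So the left side is $o\big(F(\lambda_+(R)/R)\big)$, both for $\lambda_0>0$ and for $\lambda_0=0$. This is a contradiction.

Thus $Z$ lies in a leaf. By the constancy theorem and the density bound, it is that leaf with multiplicity one. This also completes the induction.\qed

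\section{Entire Minimal Graphs}

Let $C$ be strict. Then $K=C\times\R\subset\R^{n+2}$ is strict as well. We write $X=(x,y)$ and $\langle X\rangle=\max\{1,|X|\}$, and we denote balls in $\R^{n+2}$ by $\mathbf B$. We regard $\rho,\lambda,f,\varphi$ as functions independent of $y$. The proof of \ref{nc} uses only that $f$ is an increasing Lipschitz parameter for the leaves. So \ref{nc} applies to $K$ with this $f$, in balls centered at any point of the $y$-axis.

\subsection{Jacobi Fields on $C\times\R$}

Let $\Gamma=\reg C\cap\p B_1$. By (\ref{H}), the Jacobi form of $\Gamma$ plus a multiple of $\int\zeta^2$ controls $\int|\nabla\zeta|^2+\zeta^2/\rho^2$. So its domain embeds compactly into $L^2(\Gamma)$, and there is an orthonormal basis of eigenfunctions $\phi_i$. They give Jacobi fields of finite energy
\[\xi_i=|x|^{\alpha_i}\phi_i,\qquad-\tfrac{n-2}2<\alpha_0=-\gamma<\alpha_1\le\alpha_2\le\dots\to\infty .\]
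Every Jacobi field of finite energy on $C\cap B_r$ is a series in the $\xi_i$, since the second indicial roots give infinite energy at the tip. By \ref{lin}, each $\xi_i/\varphi$ is bounded on bounded sets.

Let $m$ be the largest index with $\alpha_m\le1-\gamma$, and set
\[\mathcal V=\operatorname{span}\{y\varphi,\ \xi_0,\dots,\xi_m\}.\]
Choose $g_0,\dots,g_m\in C_c^\infty(\Gamma)$ with $\int_\Gamma g_i\varphi\,\phi_l=\delta_{il}$ for $l\le m$, and extend them continuously to $\p B_1$. For $p\in\R^{m+1}$ write $g_p=\sum p_ig_i$. Add $cy\varphi$ to the finite energy Jacobi field on $C\cap B_1$ with boundary values $g_p\varphi$. This gives
\[v_{c,p}=cy\varphi+\sum_{i\le m}p_i\xi_i+\sum_{i>m}b_i(p)\,\xi_i\quad\mbox{on } K\cap(B_1\times\R),\]
where the $b_i$ are linear and $\sum b_i(p)^2\lesssim|p|^2$.

\begin{lemma}[Classification]\label{cls}
(i) A Jacobi field on $\reg K$ with $|v|\lesssim\langle X\rangle\varphi$ lies in $\mathcal V$.

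(ii) Let $v$ be a Jacobi field on $\reg K\cap(B_1\times\R)$ with continuous boundary values $(cy+g_p)\varphi$. If $|v|\lesssim\langle X\rangle^N\varphi$ for some $N$, then $v=v_{c,p}$.
\end{lemma}

\pf (i) Apply (\ref{cac}) and its gradient version to $|v|$ and to difference quotients in $y$. They show that $\p_yv$ has finite energy, and that its $L^2$-norm on $\mathbf B_R$, $R\ge1$, is bounded by a fixed multiple of that of $\varphi$. By \ref{lin}, $|\p_yv|\lesssim\varphi$. By \ref{ground}(i), $\p_yv=c\varphi$. The series of $v-cy\varphi$ on $C$ contains only degrees at most $1-\gamma$.

(ii) Extend $|v-v_{c,p}|$ by zero. This is a subsolution of finite energy on $K$, supported in $\{\rho\le1\}$. By (\ref{cac}), its $L^2$-norm on $\mathbf B_R$ vanishes or grows exponentially in $R$. The growth bound excludes the latter.\qed

We fix a continuous map $\chi=(\chi_*,\chi_0,\dots,\chi_m)$ with compact support in $\mathbf B_1\cap\{\rho>0\}$. We take $\chi_*$ odd and the $\chi_i$ even in $y$, and require that $\int_K\chi v$ gives the coordinates of each $v\in\mathcal V$ in the basis above. Set
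\[\mathcal L_R(c,p)=\int_K\chi(X)\,R\,v_{c,p}(X/R).\]
Its first component is $R^\gamma c$. The others are $R^{1-\alpha_i}p_i+O(R^{1-\alpha_{m+1}}|p|)$. So there is $R_0\ge2$ such that $\mathcal L_R$ is invertible for all $R\ge R_0$.

\subsection{Dirichlet Problems on Large Balls}

For $R\ge R_0$, $c>0$ and $p\in\R^{m+1}$, let $u$ solve the minimal surface equation on $B_R$ with boundary values
\[u(x)=\frac Rc\big(f(x/R)-g_p(x/R)\big).\]
The solution exists, is unique and depends continuously on $(R,c,p)$, cf.~[GT], Ch.~16. Let $G=G(R,c,p)$ be its graph. Let $E^+$ and $E^-$ be the closed regions above and below $G$ in $\overline B_R\times\R$. The mass ratios of $G$ are bounded in terms of $n$. We define
\[\mathbf m(G)=\int_{\R^{n+2}}\chi\,(1_{E^+}-1_{\{f<0\}}),\qquad\Phi(X)=f(x/\langle X\rangle)\,\min\{\langle X\rangle,R\}^\gamma,\]
\[M(G)=\max\Big\{\sup_{E^+}\Phi,\ \sup_{E^-}(-\Phi),\ R^\gamma(c+|p|)\Big\}.\]
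Both $\mathbf m$ and $M$ are continuous in $(R,c,p)$, since $\Phi\to0$ on the cylinder as $|y|\to\infty$.

We note three properties of $\Phi$. First, $|\Phi|$ does not decrease when $x$ moves outwards along a ray with $y$ fixed. Second, the boundary condition and (\ref{pot}) give
\begin{equation}\label{lat}
\pm\Phi\lesssim R^\gamma(c+|p|)\quad\mbox{on } E^\pm\cap(\p B_R\times\R).
\end{equation}
Third, (\ref{pot}) and the bound $|F(2t)|\le2^{n+1}|F(t)|$ give, for $r\ge1$ and $|X|\lesssim r$,
\begin{equation}\label{res}
|f(x/r)|\lesssim|\Phi(X)|\,\min\{r,R\}^{-\gamma}.
\end{equation}

\begin{lemma}[Linearization]\label{lz}
Let $G_j=G(R_j,c_j,p_j)$ with $M_j=M(G_j)\to0$. Let $1\le r_j\le R_j$ and $\Lambda_j=M_jr_j^{-\gamma}$. Along a subsequence, the heights of $r_j^{-1}G_j$ over $K$, divided by $\Lambda_j$, converge to a Jacobi field $v$. The convergence is locally uniform on $\{\rho>0\}$, up to the lateral boundary. Moreover:
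\begin{enumerate}
\item[(i)] If $R_j/r_j\to\infty$, then $v\in\mathcal V$. If $r_j=R_j$, then $v=v_{c,p}$ with $(c,p)=\lim(c_j,p_j)/\Lambda_j$. If $R_j/r_j$ is bounded, $v$ is a rescaling of this field.
\item[(ii)] If $r_j\to\infty$, then $v$ contains no $\xi_i$ with $\alpha_i<1-\gamma$.
\item[(iii)] The coefficients of $y\varphi$ and of the $\xi_i$ with $\alpha_i=1-\gamma$ are the same for any two choices of $(r_j)$, along a common subsequence.
\end{enumerate}
\end{lemma}

\pf By the definition of $M$, the rescaled regions $E_j^+$ converge to $\{f<0\}$ within the cylinder. So the graphs converge to $K$ with multiplicity one. By \ref{ground}(iii), the normalized heights are locally bounded, and they subconverge to a Jacobi field $v$ with $|v|\lesssim\langle X\rangle^{1+\gamma}\varphi$. For $|X|\le\lim R_j/r_j$ we have $|v|\le\langle X\rangle\varphi$. If $r_j\to\infty$, we even have $|v|\le|X|\varphi$ there.

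Let $r_j=R_j$. The normalized heights of $\p G_j$ converge to $(cy+g_p)\varphi$. At regular points, $K$ meets the lateral boundary in a smooth hypersurface, so there are local upper and lower barriers $b$ for $J$ with strict differential inequalities. The graphs of $\Lambda_j(b+s\varphi)$, for bounded $s$, are barriers for $R_j^{-1}G_j$. Sliding in $s$ shows that the convergence is uniform up to the boundary. Now \ref{cls} gives (i), and the bound $|v|\le|X|\varphi$ gives (ii).

For (iii) we need an error term that is summable over the scales. We drop the index $j$. Let $\xi$ be one of the fields in (iii). Its degree is $\alpha=1-\gamma$.

\textbf{One scale.} Let $1/8\le r\le R/2$. Rescale by $r$, and consider the annulus $2/3<|X|<3/2$. Near it, $E^+$ contains $\{f<-a\}$ and is contained in $\{f\le a\}$, where $a\asymp Mr^{-\gamma}$. Put $s=a^{1/(2n+2)}$.

Where $\rho\gtrsim s$, the leaves $\{f=\pm a\}$ are graphs over $K$. By (\ref{fd}), the difference $H$ of their heights satisfies $H\lesssim a\rho^{-n}\lesssim a^{1/2}\rho$. By Allard's theorem, Schauder estimates and the Harnack inequality for $H$, the hypersurface $G$ is there the graph of a function $h$ with
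\[|h|+\rho|\nabla h|+\rho^2|\nabla^2h|\lesssim H,\qquad|Jh|\lesssim H^2\rho^{-3}\lesssim a^{1/2}H\rho^{-2}.\]
Now $H$ is comparable to the integral of the speeds $1/|\nabla f|$ over the levels $|\tau|\le a$. So (\ref{agm}) and Minkowski's inequality give $\int H^2\rho^{-2-\eta}\lesssim a^2$. Also $\int\xi^2\rho^{-2-\eta}\lesssim1$, because $|\xi|\lesssim\varphi$.

Let $\tilde h$ be $h$ cut off at $\rho\asymp s$. The cut-off produces terms $\lesssim H\rho^{-2}$ on $\{\rho\asymp s\}$. The Cauchy--Schwarz inequality gives, on the annulus,
\begin{equation}\label{err}
\int|J\tilde h|\,|\xi|\lesssim(a^{1/2}+s^\eta)\,a\lesssim a^{1+\eta'},\qquad\int\tilde h^2\lesssim a^2,
\end{equation}
for a fixed $\eta'>0$.

\textbf{Summation.} Return to the original scale. Choose the cut-off as a fixed function of $\tilde\rho\,|X|^{-1}(M|X|^{-\gamma})^{-1/(2n+2)}$, so that a single function $\tilde h$ serves for all $r$. Set
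\[\beta(r)=\int_{K\cap\p\mathbf B_1}\tilde h(r\omega)\,\xi(\omega)\,d\omega,\qquad W(r)=r^{-\alpha}\big(r\beta'(r)+(n-1+\alpha)\beta(r)\big).\]
Since $J\xi=0$ and $\dim K=n+1$, we have
\[W'(r)=r^{1-\alpha}\int_{K\cap\p\mathbf B_1}(J\tilde h)(r\omega)\,\xi(\omega)\,d\omega .\]
By (\ref{err}), the variation of $W$ over a dyadic interval at scale $r$ is $\lesssim M^{1+\eta'}r^{-\gamma\eta'}$. So the oscillation of $W/M$ on $[1/8,R/2]$ tends to zero.

By the $L^2$-bound in (\ref{err}), the functions $t\mapsto W(r_jt)/M_j$ converge on $(1/8,1/2)$, as distributions, to the same expression for $v$. By orthogonality of the $\phi_i$ and parity in $y$, that expression is a fixed positive multiple of the coefficient of $\xi$ in $v$. This proves (iii).\qed

\begin{proposition}[A Priori Estimate]\label{ap}
There are $M_0,N_0>0$, independent of $R\ge R_0$, so that $M(G)\le M_0$ implies $M(G)\le N_0\,|\mathbf m(G)|$.
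\end{proposition}

\pf Otherwise there are $G_j$ with $M_j\to0$ and $\mathbf m(G_j)/M_j\to0$.

We first show that all limits in \ref{lz} vanish. The limit for $r_j=1$ satisfies $\int_K\chi v=0$. If $R_j$ is bounded, the claim follows from the invertibility of $\mathcal L_R$. If $R_j\to\infty$, this limit lies in $\mathcal V$, so it is zero. By \ref{lz}(ii) and (iii), each limit with $r_j\to\infty$ then has zero coefficients for $y\varphi,\xi_0,\dots,\xi_m$. By \ref{lz}(i) it is zero. In particular
\[R_j^\gamma(c_j+|p_j|)=o(M_j).\]

By (\ref{lat}) and the monotonicity of $|\Phi|$ along rays, there are points $X_j\in G_j$ with $|\Phi(X_j)|=M_j$. We may assume that $\Phi(X_j)>0$. Set
\[r_j=\langle X_j\rangle,\qquad\Lambda_j=M_j\min\{r_j,R_j\}^{-\gamma},\qquad Z_j=r_j^{-1}G_j\cap\mathbf B_2\cap\{f>\Lambda_j/2\}.\]
By (\ref{lat}) and (\ref{res}), the boundary of $r_j^{-1}G_j$ does not meet $Z_j$. So $Z_j$ is a minimal set in $\mathbf B_2\cap\{f>\Lambda_j/2\}$, and $f\lesssim\Lambda_j$ on it.

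Moreover $\rho\to0$ uniformly on $Z_j$. If $r_j/R_j$ is bounded, this holds because the limits in \ref{lz} vanish. If $r_j/R_j\to\infty$, it holds because $\rho\le|x|\le R_j/r_j$. So \ref{nc}(i) gives $f\le3\Lambda_j/4$ on $Z_j\cap\overline{\mathbf B}_1$. But $f=\Lambda_j$ at $X_j/r_j$.\qed

\subsection{The Degree Argument}

\begin{proposition}[Solutions with Prescribed Modes]\label{deg}
For every sufficiently small $\ve>0$ and every $R\ge R_0$, there is a graph $G=G(R,c,p)$ with $\mathbf m(G)=(\ve,0)$ and $M(G)\le N_0\ve$.
\end{proposition}

\pf Consider the equation $\mathbf m=(\ve,0)$ on the bounded open sets
\[\mathcal O_R=\{(c,p)\,|\,c>0,\ M(G(R,c,p))<2N_0\ve\}.\]
By \ref{ap}, its solutions satisfy $M\le N_0\ve$.

For small $\ve$ they also satisfy $R^\gamma c\ge\ve/2$. Indeed, take solutions with $\ve_j\to0$. In \ref{lz}, the coefficient of $y\varphi$ is $\lim\ve_j/M_j>0$ for $r_j=1$, and it is $\lim R_j^\gamma c_j/M_j$ for $r_j=R_j$. These agree by \ref{lz}(iii).

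So the solution set is compact over compact intervals of $R$. Hence the Brouwer degree of $\mathbf m$ on $\mathcal O_R$ at $(\ve,0)$ does not depend on $R$. We compute it for $R=R_0$.

First, $M\to0$ as $(c,p)\to0$. Otherwise, by (\ref{lat}), the graphs would contain a bounded sequence of points with, say, $\lambda\ge2t>0$. Their boundaries leave $\{\lambda\ge t\}$ on every bounded set. So their parts in $\{\lambda>t\}$ would subconverge to a nonempty minimal set in $\{\lambda>t\}$, contained in $\{|x|\le R_0\}$. This contradicts \ref{liou} for $K$, because $w$ does not depend on $y$.

Now \ref{lz} gives $\mathbf m=\mathcal L_{R_0}(c,p)+o(M)$. Together with \ref{ap} this yields $M\lesssim c+|p|$, and thus
\[\mathbf m=\mathcal L_{R_0}(c,p)+o(c+|p|).\]
So, for small $\ve$, all solutions in $\mathcal O_{R_0}$ lie in the ball of radius $\ve R_0^{-\gamma}/2$ around $(\ve R_0^{-\gamma},0)$. Conversely, all solutions in this ball lie in $\mathcal O_{R_0}$ by \ref{ap}. The degree on the ball is that of $\mathcal L_{R_0}$, which is $\pm1$.\qed

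\noindent\textbf{Proof of Theorem 2}\quad Consider graphs as in \ref{deg} with $\ve_j\to0$, and scales $r_j\ge1$ with $R_j/r_j\to\infty$. By \ref{lz} we have $M_j\asymp\ve_j$, and the heights of $r_j^{-1}G_j$, divided by $\ve_jr_j^{-\gamma}$, converge to $y\varphi$. So $f/(\ve_jr_j^{-\gamma})\to y$ on the rescaled graphs, locally uniformly where $\rho>0$.

In the balls $\mathbf B_2(0,\pm4)$ we have $2\le\pm y\le6$. Apply \ref{nc}(i) in these balls from both sides, using (\ref{res}). We conclude that there are a small $\ve$ and a large $N$ with the following property. For all $r\ge1$ and $R\ge Nr$, the solution $u_R$ from \ref{deg} satisfies
\begin{equation}\label{lev}
\ve r^{-\gamma}\le\pm f(x/r)\le7\ve r^{-\gamma}\quad\mbox{whenever } |x|\le r\mbox{ and } u_R(x)=\pm4r .
\end{equation}
We fix this $\ve$.

By (\ref{pot}), such points $x$ have $|x|\ge|\lambda(x)|=r^{1/(1+\gamma)+o(1)}$, uniformly in $R$. Also the graph of $u_R$ meets $\mathbf B_1$, because $\chi_*$ is odd and the first component of $\mathbf m$ is nonzero. By continuity, for large $r$,
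\[|u_R|<4r\quad\mbox{on a ball around $0$ of radius } r^{1/(1+\gamma)+o(1)} .\]
So the $u_R$ are locally uniformly bounded as $R\to\infty$. By the interior gradient estimate, cf.~[GT], Ch.~16, they subconverge to an entire solution $u$ with $\max_{B_r}|u|\le r^{1+\gamma+o(1)}$.

The bound $M\le N_0\ve$ passes to the limit. For $|X|\ge1$ it says that $f(x/|X|)\le N_0\ve|X|^{-\gamma}$ above the graph of $u$, and that $f(x/|X|)\ge-N_0\ve|X|^{-\gamma}$ below it. So every blow-down of the region above the graph is $\{\lambda<0\}\times\R$. Thus $C\times\R$ is the only tangent cone at infinity.

Finally, fix a unit vector $e$ with $\lambda(e)>0$. For large $r$, the point $(re,4r)$ lies below the graph of $u_R$. By (\ref{lev}), so do all points $(se,4r)$ with $0<s\le r$ and $f(se/r)>7\ve r^{-\gamma}$. Hence $u(se)\ge4r$ for some $s=r^{1/(1+\gamma)+o(1)}$. This is the lower bound for the growth of $u$.\qed

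\end{document}
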